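\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,sectsty,palatino}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Act}{\operatorname{Act}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cInd}{\operatorname{c-Ind}}
\newcommand{\KC}{\mathrm{KC}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Mant}{\mathrm{Mant}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ad}{\mathrm{ad}}
\renewcommand{\hat}{\widehat}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
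\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fct}[thm]{Fact}

\sectionfont{\centering\scshape\normalsize}
\subsectionfont{\bfseries\normalsize}
\numberwithin{equation}{section}

\begin{document}

\begin{center}\large\scshape
The Kottwitz conjecture for regular supercuspidal $L$-packets
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We compute the contribution of a regular supercuspidal $L$-packet to the cohomology of local shtuka spaces, including the action of the Weil group. The group is any tamely ramified $p$-adic group, the cocharacter is arbitrary, and $p$ is not too small. The answer is Kottwitz's formula, with the members of the packet labelled by endoscopy and the Weil group acting through the Fargues--Scholze parameter. For packets attached to maximally unramified tori this is Kottwitz's conjecture for Kaletha's correspondence, and it holds for every odd $p$ prime to the order of the Weyl group. The proof is local.
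\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a $p$-adic field $F$ and let $\varphi$ be a supercuspidal Langlands parameter. The refined local Langlands conjecture attaches to $\varphi$ a packet $\Pi_\varphi(G_b)$ for each basic $b\in B(G)$. It labels the members by representations of $S_\varphi=\mathrm{Cent}(\varphi,\hat G)$, and the labels are determined by the endoscopic character identities. Kottwitz predicted that the same labels govern the cohomology of Rapoport--Zink spaces \cite[Conjecture 5.1]{Rap}. Let $\mu$ be a conjugacy class of cocharacters with reflex field $F_\mu$, let $b\in B(G,\mu)$ be basic, and let $\rho\in\Pi_\varphi(G_b)$. Write $\Mant_{b,\mu}(\rho)$ for the $\rho$-part of the cohomology of the tower of local shtukas, a virtual representation of $G(F)\times W_{F_\mu}$. In the form given in \cite[Conjecture 1.0.1]{HKW}, the conjecture reads
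\begin{equation}\label{eq:kott}
\Mant_{b,\mu}(\rho)=\sum_{\pi\in\Pi_\varphi(G)}\pi\boxtimes\Hom_{S_\varphi}(\delta_{\pi,\rho},r_\mu\circ\varphi).
\end{equation}
Here $\delta_{\pi,\rho}$ is the label of $\rho$ tensored with the dual of the label of $\pi$. Its definition for general $G$ rests on Kaletha's comparison of rigid inner forms and isocrystals \cite{KalIso}.

Hansen, Kaletha and Weinstein \cite{HKW} deduced \eqref{eq:kott} from the character identities, up to a non-elliptic error, after forgetting the Weil group. With the Weil group included, it is known for general linear groups \cite{HT,Far,Shin}, and in many cases for unitary groups \cite{BMN,BMHN}, for $\mathrm{GSp}_4$ \cite{Ham} and for orthogonal groups \cite{Peng}. These proofs use global Shimura varieties. On the local side, Takaya \cite{Tak} has studied explicit neighbourhoods of unramified CM points, and Cotner and Feng \cite{CF1,CF2} have compared the Fargues--Scholze parameters of tame supercuspidal representations with Kaletha's.

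Knowing the Fargues--Scholze parameter does not settle \eqref{eq:kott}. Suppose that $\hat G=\mathrm{Sp}_{2n}$, that $r_\mu$ is the standard representation, and that $\varphi=\varphi_1\oplus\dots\oplus\varphi_n$ with $\dim\varphi_i=2$. By \cite{HKW}, $n$ members of the packet occur, each with multiplicity two. By the spectral action of \cite{FS}, each carries one of the $\varphi_i$. Neither result says which one. The aim of this paper is to solve this matching problem for the regular supercuspidal packets of \cite{KalReg,FKS}, for groups of every type and for every $\mu$.

\begin{thm}\label{thm:main}
Assume that $G$ splits over a tame extension and that $p$ is odd and prime to the order of the Weyl group. Let $\varphi$ be a regular supercuspidal parameter and $T$ the associated elliptic torus. Assume one of the following.
\begin{enumerate}
\item[(a)] The torus $T$ is maximally unramified in $G$.
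\item[(b)] The prime $p$ is at least the number of positive roots of $G$, and the packet of $\varphi$ satisfies the endoscopic character identities.
\end{enumerate}
Then all members of all the packets $\Pi_\varphi(G_b)$ have the same Fargues--Scholze parameter $\varphi^\FS$. It is the twist of $\varphi$ by an unramified cocycle with values in $\hat T^{I_F}$, so it has the same centralizer. Formula \eqref{eq:kott} holds for all $\mu$ and $\rho$, with $r_\mu\circ\varphi^\FS$ in place of $r_\mu\circ\varphi$. In case {\rm(a)} we have $\varphi^\FS=\varphi$.
\end{thm}

Case (a) contains all unramified tori, in any depth, and all regular parameters of depth zero. The character identities in (b) are a theorem when $p\ge(2+e)n$, where $e$ is the ramification degree of $F/\Q_p$ and $n$ is the dimension of a faithful representation of $G$ \cite[\S4.4]{FKS}. For large $p$ the theorem therefore covers every regular supercuspidal parameter. What we know about the relation between $\varphi^\FS$ and $\varphi$ comes from \cite{CF2}. We do not prove that the unramified twist is trivial in case (b), and we do not treat non-regular parameters.

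The proof uses Smith theory. Its use for $p$-adic groups goes back to Treumann and Venkatesh \cite{TV}, and Feng \cite{Fen} brought it to the Fargues--Fontaine curve. From Cotner and Feng we take three further ideas: combining information from several primes $\ell$ by means of Scholze's motivic theory \cite{Sch}, creating torsion elements by unramified base change of large prime degree, and descending to the centralizers of these elements. They use these ideas to compute the parameter of one representation. We have to compare two representations, attached to two embeddings of $T$.

To do so, we let an element $\gamma\in T(F)$ of prime order $\ell$ act on the shtuka space through both embeddings at once. The fixed locus is a shtuka space for the centralizer of $\gamma$, and it remembers the relative position of the embeddings. With integral coefficients this gives an exact identity of traces, so nothing is lost when $\ell$ divides the order of $\pi_0(S_\varphi)$. This matters for ramified tori, where only small primes are available. The centralizer need not be a twisted Levi subgroup, and no homomorphism of dual groups is needed. When the supply of torsion elements is exhausted, a variant of the $z$-embeddings of \cite[\S5.1]{KalIso} turns all remaining labels into central modifications.

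Section \ref{sec:rev} reviews the packets and the Hecke operators, and reduces Theorem \ref{thm:main} to a statement $\KC(G,T,\theta)$. Section \ref{sec:smith} proves the trace identity. Section \ref{sec:desc} uses it to establish $\KC(G,T,\theta)$ when $T(F)$ has enough torsion and $\theta$ is sufficiently generic. Section \ref{sec:bc} removes these two conditions.

\section{Notation}

The field $F$ is a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$ of order $q$. We write $\Gamma\supset W_F\supset I_F\supset P_F$ for its Galois, Weil, inertia and wild inertia groups. All reductive groups are connected and split over a tame extension, and $p\nmid2|\Omega|$, where $\Omega$ is the absolute Weyl group.

Representations have coefficients in $\overline\Q$, in which we fix $\sqrt p$. Given a prime $\ell\ne p$, we choose an embedding $\overline\Q\to\overline\Q_\ell$. We let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_\ell$, and $\FF$ its residue field. Congruences are taken in $\FF$. An element of a profinite group is $\ell$-regular if its pro-order is prime to $\ell$.

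\section{Supercuspidal packets and Hecke operators}\label{sec:rev}

In this section we collect the results that we use and restate the problem in terms of embeddings of a torus.

\subsection{Review of regular supercuspidal packets}\label{sub:packets}

Let $T\subset G$ be a tame elliptic maximal torus with root system $R$. The group $\Lambda=\{\lambda(\varpi):\lambda\in X_*(T)^\Gamma\}$ is central in $G(F)$ and cocompact in $T(F)$. Both sides of \eqref{eq:kott} are compatible with twisting by unramified characters of $(G/G_{\rm der})(F)$. We may therefore consider only characters of $T(F)/\Lambda$, and these have finite order.

The group $\bar T=T(F)/\Lambda T(F)_{0+}$ is finite of order prime to $p$. We call its characters \emph{tame}. Let $\cU$ be the group of characters of $T(F)/\Lambda T(F)_0$. It is killed by the ramification degree of the splitting field of $T$.

A character $\theta$ determines a twisted Levi subgroup $G^0\supset T$. Its roots are those $\alpha$ for which $\theta\circ N\circ\alpha^\vee$ kills the principal units of the splitting field. We call $(G,T,\theta)$ a \emph{regular triple} if $T$ is maximally unramified in $G^0$ and the coset $\theta\cU$ has trivial stabilizer in $\Omega^\Gamma$. These are the extra regular pairs of \cite[\S3.7]{KalReg}.

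An element $b\in B(T)=X_*(T)_\Gamma$ is basic in $G$, and $T$ is a maximal torus of $G_b$. The construction of \cite{Yu}, \cite[\S\S3.4--3.7]{KalReg} and \cite[\S4.1]{FKS} gives an irreducible supercuspidal representation
\[ \pi_{\theta,b}=\cInd_K^{G_b(F)}\tau_\theta,\qquad \tau_\theta=\tau_\theta^0\otimes\kappa. \]
It uses a Howe factorization $\theta=\phi_{-1}\phi_0\cdots\phi_d$, whose factors we take trivial on $\Lambda$. We need the following properties.

\begin{enumerate}
\item[(Y1)] We have $K=K^0K^+$, where $K^0=T(F)G^0_b(F)_{x,0}$ and $K^+$ is a normal pro-$p$ subgroup. Moreover $K/\Lambda K^+=\bar T\cdot\sG(k)$, where $\sG$ is the reductive quotient of the parahoric subgroup. The restriction of $\kappa$ to $K^+$ is the unique irreducible representation lying over a certain character $\hat\theta$ of a normal subgroup. On $K^0$, the representation $\kappa$ is the tensor product of $\phi_0\cdots\phi_d$, of the sign character $\epsilon$ of \cite{FKS}, and of the Weil representation of a symplectic $k$-vector space $\cV$.

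\item[(Y2)] The representation $\tau^0_\theta$ factors through $\bar T\cdot\sG(k)$. It extends the irreducible Deligne--Lusztig representation attached to $\phi_{-1}$ and to the torus $\sT\subset\sG$ given by $T$. If $su$ is a Jordan decomposition and $\mathsf C$ is the connected centralizer of $s$ in $\sG$, then
\[ \tr\tau_\theta^0(su)=\pm\sum_{\substack{h\in\mathsf C(k)\backslash\sG(k)\\ h^{-1}sh\in\bar T}}\phi_{-1}(h^{-1}sh)\,Q^{\mathsf C}_{h\sT h^{-1}}(u). \]
Here $Q$ is the Green function and the sign depends only on the ranks of $\sG$ and $\sT$. Twisting $\theta$ by a tame character twists $\phi_{-1}$ and leaves $K$ and $\kappa$ unchanged.

\item[(Y3)] Suppose that $b,b'$ have the same class in $B(G)$ and $\pi_{\theta,b}\cong\pi_{\theta',b'}$. Then the two embedded pairs are rationally conjugate. Thus $\theta'={}^n\theta$ for some $n\in\Omega^\Gamma$, and $b=b'$ in $B(T)$ if this $n$ is trivial.
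\end{enumerate}

Let $\varphi_\theta$ be the parameter of $\theta$ composed with the $L$-embedding $j:{}^LT\to{}^LG$ of \cite[\S4.2]{FKS}. Up to unramified twists, the $\varphi_\theta$ are exactly the regular supercuspidal parameters. Their centralizer is $S=\hat T^\Gamma$, and $X^*(S)=B(T)$. Using the finite form of the $L$-group, we can take $\varphi_\theta$ to have finite image. A prime dividing the order of this image divides $2$, the order of $\theta$, or the degree of the splitting field of $T$.

Let $I_T\subset I_F$ be the kernel of the action on $X_*(T)$. The embedding $j$ is built from minimally ramified $\chi$-data. It is unchanged by tame twists of $\theta$, and its restriction to inertia is unchanged by unramified base change. On $I_T$ it contributes only elements of order at most two. So if $w\in I_T$ has odd order, $\varphi_\theta(w)\in\hat T$ depends only on $(T,\theta)$ and not on $G$.

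The packets of $\varphi_\theta$ consist of the $\pi_{\theta,b}$ with $b\in B(T)$. Their labels are the invariants of the embeddings of $T$ in rigid cohomology \cite[\S5.3]{KalReg}. By \cite[Proposition 3.3 and \S4.2]{KalIso} and the definition in \cite[\S2.3]{HKW}, this gives
\begin{equation}\label{eq:delta}
\delta_{\pi,\rho}=b-b'\in X^*(S)\qquad\text{for }\rho=\pi_{\theta,b},\ \pi=\pi_{\theta,b'}.
\end{equation}

\begin{lem}\label{lem:ext}
A parameter that agrees with $\varphi_\theta$ on $I_F$ is conjugate to $\varphi_{\theta\chi}$ for a unique character $\chi$ of $T(F)/T(F)_0$.
\end{lem}

\begin{proof}
Let $Z$ be the centralizer of $\varphi_\theta(I_F)$. Regularity says that $Z$ normalizes $\hat T$ and that Frobenius has no non-trivial fixed point in the finite group $Z/\hat T^{I_F}$ \cite[\S5.2]{KalReg}. Hence $g\mapsto g\Fr(g)^{-1}$ is a bijection of this group. The given parameter sends $\Fr$ to $z\varphi_\theta(\Fr)$ with $z\in Z$, and after conjugation by $Z$ we have $z\in\hat T^{I_F}$. Unramified classes with values in $\hat T^{I_F}$ correspond to characters of $T(F)/T(F)_0$. An element conjugating two such parameters lies in $Z$ and has Frobenius-fixed image in $Z/\hat T^{I_F}$, so it lies in $\hat T^{I_F}$.
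\end{proof}

\subsection{Review of Hecke operators}

We regard $\pi_{\theta,b}$ as a sheaf on $\Bun_G$, extended by zero from its stratum. For $V=r_\mu$ let $\cS_V$ be the Satake sheaf and $T_V$ the Hecke operator. We normalize it as in \cite[\S6.4]{HKW}, so that it lowers the Kottwitz invariant by $\mu$ and $\Mant_{b,\mu}(\rho)$ is the class of $i_1^*T_Vi_{b*}\rho$. For $\delta\in B(T)$ we write $V[\delta]$ for the $\delta$-eigenspace of $S$.

\begin{fct}[{\cite[Theorem 1.1.1]{CF2}}]\label{fct:cf}
An irreducible supercuspidal representation is non-singular if and only if its Fargues--Scholze parameter is supercuspidal. In that case this parameter and Kaletha's have conjugate restrictions to $I_F$. They are conjugate if the associated torus is maximally unramified.
\end{fct}

By Lemma \ref{lem:ext} and compatibility with central characters, the Fargues--Scholze parameter of $\pi_{\theta,b}$ is $\varphi_{\theta\chi}$ for a unique $\chi\in\cU$. We denote this representative by $\varphi_{\theta,b}$. It is independent of $\ell$ by \cite[Theorem 1.1]{Sch}.

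\begin{fct}[{\cite[\S X.2]{FS}}]\label{fct:act}
Sheaves with parameter $\varphi_{\theta,b}$ are supported on the basic strata and have supercuspidal stalks. The category of such sheaves of finite length has autoequivalences $\Act_\delta$, $\delta\in X^*(S)$, with $\Act_\delta\Act_{\delta'}\cong\Act_{\delta+\delta'}$. In the Grothendieck group,
\[ T_V\pi_{\theta,b}=\sum_\delta\Act_\delta\pi_{\theta,b}\boxtimes\bigl(V[\delta]\circ\varphi_{\theta,b}\bigr). \]
\end{fct}

When $S$ is infinite, one applies the spectral action on the formal neighbourhood of $\varphi_{\theta,b}$. This is the product of $BS$ and the formal group of unramified central twists.

The object $\Act_\delta\pi_{\theta,b}$ has only scalar endomorphisms and no negative self-extensions. So it is a shift of an irreducible supercuspidal representation. By Fact \ref{fct:cf} and Lemma \ref{lem:ext}, that representation lies in the packet of some $\varphi_{\theta\chi}$. Thus
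\begin{equation}\label{eq:act}
\Act_\delta\pi_{\theta,b}\cong\pi_{\theta\chi,b'}[n_\delta]
\end{equation}
with $\chi\in\cU$ and $b'\in B(T)$, both unique by (Y3).

\begin{lem}\label{lem:sign}
The integers $n_\delta$ are even.
\end{lem}

\begin{proof}
Let $d(\pi)>0$ be the formal degree of a supercuspidal representation $\pi$ divided by that of the Steinberg representation. The constant term of the local character expansion of $\pi$ is $(-1)^{\rm rk}d(\pi)$, where ${\rm rk}$ is the semisimple $F$-rank \cite{HC,Rog}. By \cite[Theorem 6.5.2]{HKW}, the character of $T_V\pi$ at an elliptic element $g$ is $\sum_\lambda\dim V[\lambda]\,\Theta_\pi(g_\lambda)$ times the Kottwitz signs of the two groups. Here $\lambda$ runs over the weights of $V$, and $g_\lambda$ is the image of $g$ under an embedding of its centralizer determined by $\lambda$.

Put $g=\exp(\varpi^{2m}X)$. For large $m$ both sides are polynomials in $q^m$. Writing $\Act_\delta\pi=\pi_\delta[n_\delta]$ and comparing constant terms, we get
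\[ \sum_\delta\dim V[\delta]\,(-1)^{n_\delta}d(\pi_\delta)=\dim V\cdot d(\pi). \]
The function $d$ takes finitely many values on the $\pi_{\theta\chi,b'}$, since $X_*(T)^\Gamma$ has finite index in $B(T)$. Choose $\pi$ in the orbit of $\pi_{\theta,b}$ with $d(\pi)$ maximal. Every $\delta$ occurs in some $V$, so all $n_\delta$ are even for this $\pi$. By additivity in $\delta$ they are even on the whole orbit.
\end{proof}

\subsection{The statement $\KC(G,T,\theta)$}

Let $\Delta_\theta(b,b')$ be the set of $\delta$ for which \eqref{eq:act} holds with the given $b'$ and some $\chi$. As $b'$ varies, these finite sets partition $B(T)$. Let $M_\theta(b,b';V)$ be the sum over $\chi\in\cU$ of the multiplicity spaces of $\pi_{\theta\chi,b'}$ in $T_V\pi_{\theta,b}$. By Fact \ref{fct:act} and Lemma \ref{lem:sign}, as a representation of $W_{F_\mu}$,
\begin{equation}\label{eq:mult}
M_\theta(b,b';V)=\bigoplus_{\delta\in\Delta_\theta(b,b')}V[\delta]\circ\varphi_{\theta,b}.
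\end{equation}

\begin{lem}\label{lem:indep}
The character of $M_\theta(b,b';V)$ does not depend on $\ell$ or on the embedding $\overline\Q\to\overline\Q_\ell$.
\end{lem}

\begin{proof}
In \cite{Sch} the Hecke operators are constructed on motivic sheaves on $\Bun_G$, compatibly with all $\ell$-adic realizations. They preserve admissible objects, and motives on $\mathrm{Div}^1$ are motives over $\bar k$ with an action of the Weil--Deligne group. So the $\tau_{\theta\chi}$-isotypic part of the stalk of $T_V\pi_{\theta,b}$ at $b'$ is a dualizable motive over $\bar k$, with coefficients in $\overline\Q$, on which $w\in W_{F_\mu}$ acts. The trace of $w$ lies in $\mathrm{End}(1)=\overline\Q$ and is preserved by each realization.
\end{proof}

We may therefore change $\ell$ at will. Let $\KC(G,T,\theta)$ be the statement that
\begin{equation}\label{eq:kc}
M_\theta(b,b';r_\mu)\cong r_\mu[b-b']\circ\varphi_{\theta,b}
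\end{equation}
for all $b,b'\in B(T)$ and all $\mu$. Let $R_0\subset R$ be the set of roots that are trivial on the maximal unramified subtorus of $T$. We view coroots as characters of $\hat T$, and consider the condition
\[ (*)\qquad\text{there is }w\in P_F\text{ with }\alpha^\vee(\varphi_\theta(w))\ne1\text{ for all }\alpha\in R_0. \]

\begin{thm}\label{thm:kc}
$\KC(G,T,\theta)$ holds for every regular triple satisfying $(*)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}, given Theorem \ref{thm:kc}]
Write $\varphi=\varphi_\theta$. In case (a) the set $R_0$ is empty. In general $R_0$ contains no root of $G^0$, so each $\alpha^\vee$ with $\alpha\in R_0$ is non-trivial on $\varphi(P_F)$. A finite $p$-group is not a union of $p$ proper subgroups, so $(*)$ also holds in case (b).

Next, only $\chi=1$ occurs in \eqref{eq:act}. In case (a), Fact \ref{fct:cf} gives $\varphi_{\theta\chi,b'}=\varphi_{\theta\chi}$, and we apply Lemma \ref{lem:ext}. In case (b), \cite[Theorem 1.0.2]{HKW} shows that $T_V\pi_{\theta,b}$ is a combination of members of the packet of $\varphi$, and by Lemma \ref{lem:sign} there is no cancellation.

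By \eqref{eq:kc}, each $\pi_{\theta,b'}$ now occurs in some $T_V\pi_{\theta,b}$. So $\varphi^\FS=\varphi_{\theta,b}$ is independent of $b$. Finally $i_{b*}\rho=i_{b!}\rho$ by Fact \ref{fct:act}, and the formula follows from \eqref{eq:kc} and \eqref{eq:delta}.
\end{proof}

\section{Comparison of the cohomology of two shtuka spaces}\label{sec:smith}

Here we compare a shtuka space with its fixed locus under an automorphism of prime order.

\subsection{Cutting out perfect complexes}

Let $b,b'$ be basic $G$-bundles. Let $\Sht_G$ be the space of modifications from $b$ to $b'$ at a fixed geometric point of the curve, divided by the free and discontinuous action of $\Lambda$. It carries a right action of $G_b(F)/\Lambda$ and a left action of $G_{b'}(F)/\Lambda$. Let $\cS$ be a universally locally acyclic complex of $\cO$-sheaves with bounded support on the local Hecke stack, defined over a finite extension $F'/F$. It is built from finitely many Satake sheaves, so it defines a Hecke operator $T_\cS$.

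Let $K\subset G_b(F)$ be an open subgroup that contains $\Lambda$ and is compact modulo $\Lambda$. Let $a\in\cO[K/\Lambda K_1]$ be an idempotent, where $K_1$ is an open normal pro-$p$ subgroup. It acts on smooth representations after averaging over $K_1$. We call $a$ \emph{cuspidal} if $P_a=\cInd_K^{G_b(F)}\cO[K/\Lambda K_1]a$ is a lattice in a finite sum of supercuspidal representations. Given cuspidal idempotents $a$ for $b$ and $a'$ for $b'$, put
\[ C_G(a,a';\cS)=R\varprojlim_n\ a'\cdot R\Gamma_c(\Sht_G,\cS/\ell^n)\cdot a. \]

\begin{fct}\label{fct:perf}
The complex $C_G(a,a';\cS)$ is perfect over $\cO$. Suppose that $g\in K$ and $g'\in K'$ commute with $a$ and $a'$, and let $w\in W_{F'}$. Then the trace of $(g,g',w)$ on it is
\[ \sum_{\pi,\pi'}\tr(g^{-1}a\mid\pi)\,\tr(g'a'\mid\pi')\,\tr\bigl(w\mid[T_\cS\pi:\pi']\bigr), \]
where $[T_\cS\pi:\pi']$ is the virtual multiplicity space.
\end{fct}

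\begin{proof}
By \cite[\S IX.3]{FS} the complex is the $\ell$-adic completion of $a'i_{b'}^*T_\cS i_{b!}P_a$. The representation $P_a$ is admissible, and $T_\cS$ preserves admissibility \cite[Theorem IX.2.2]{FS}. This gives perfectness. The formula follows from $P_a\otimes\overline\Q_\ell=\bigoplus_\pi\pi\otimes(a\pi)^*$.
\end{proof}

\subsection{Restriction to the fixed locus}

Let $\sigma$ be an automorphism of $G$ of prime order $\ell\ne p$. Assume that $H=G^\sigma$ is connected and has the same maximal split central torus as $G$. Assume that $b,b'$ come from basic $H$-bundles, and that $K,K',a,a'$ are $\sigma$-stable and $\cS$ is $\sigma$-equivariant. Let $\Br(a)\in\FF[K^\sigma/\Lambda K_1^\sigma]$ be obtained by reducing the coefficients of $a$ and discarding those outside $K^\sigma$. The next lemma is the basic observation of \cite{TV}.

\begin{lem}\label{lem:tate}
Let $D$ be a bounded complex of smooth $\FF[(K/\Lambda)\rtimes\langle\sigma\rangle]$-modules. The inclusion $aD\to D$ identifies the Tate cohomology $\hat H^*(\sigma,aD)$ with $\Br(a)\hat H^*(\sigma,D)$.
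\end{lem}

\begin{proof}
By passing to a colimit, we may assume that a small $\sigma$-stable open normal subgroup $K_2\subset K_1$ acts trivially. Since $K_2$ is pro-$p$ and $\Lambda$ is torsion-free, $(K/\Lambda K_2)^\sigma=K^\sigma/\Lambda K_2^\sigma$. Since $[K_1:K_2]\equiv[K_1^\sigma:K_2^\sigma]$, the element $\Br(a)$ can be computed at level $K_2$. There $a-\Br(a)=\sum_i\sigma^i(c)$ for some $c$. The corresponding endomorphism of $D$ factors through the induced complex $\FF[\sigma]\otimes D$, so it vanishes on Tate cohomology.
\end{proof}

\begin{pro}\label{pro:smith}
Let $a_H,a'_H$ be cuspidal idempotents for $H$ that lift $\Br(a),\Br(a')$. Let $\cS|_H$ be the pull-back of $\cS$ to the local Hecke stack of $H$. Put $C=C_G(a,a';\cS)$ and $C_H=C_H(a_H,a'_H;\cS|_H)$, and let $w\in W_{F'}$.
\begin{enumerate}
\item We have $\tr(w\mid C)\equiv\tr(w\mid C_H)$.
\item If $w$ is an $\ell$-regular element of inertia, then $\tr(\sigma w\mid C)=\tr(\sigma w\mid C_H)$.
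\end{enumerate}
\end{pro}

\begin{proof}
A modification commutes with $\sigma$ exactly when it is a modification of $H$-bundles. As $\Lambda$ is torsion-free, dividing by it creates no further fixed points. So the fixed locus of $\sigma$ is the closed subspace $\Sht_H\subset\Sht_G$. On its complement $U$ the action is free, and the push-forward of $\cS\otimes\FF$ to $U/\langle\sigma\rangle$ has stalks induced from the trivial group. The support of $\cS$ has finite cohomological dimension. Hence $R\Gamma_c(U,\cS\otimes\FF)$ has finite Tor-dimension over $\FF[\sigma]$, and its Tate cohomology vanishes.

Restriction to $\Sht_H$, followed by $a_H$ and $a_H'$, defines a map $C\to C_H$ that commutes with $\sigma$ and $w$. By Lemma \ref{lem:tate}, its reduction is an isomorphism on Tate cohomology. Its cone $Y$ is thus perfect over $\cO$, and $Y\otimes\FF$ has no Tate cohomology. It follows that $Y$ is perfect over the local ring $\cO[\sigma]$, so it is represented by a finite complex of finite free modules.

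An $\cO[\sigma]$-linear endomorphism of a finite free module has $\cO$-trace divisible by $\ell$. This proves (1). In (2), the element $w$ acts with finite order prime to $\ell$. Its eigenspaces are direct summands of $Y$, so they are perfect over $\cO[\sigma]$, and $\sigma$ has trace zero on each.
\end{proof}

\section{Reducing $\KC$ to groups with fewer roots}\label{sec:desc}

We now apply Proposition \ref{pro:smith} to inner automorphisms. It gives traces of inertial elements only, so we work with characters for which one such element detects all labels.

\subsection{Idempotents and congruences}

Let $\Xi$ be an $\Omega^\Gamma$-stable group of tame characters containing $\cU$. Let $(G,T,\theta)$ be a regular triple such that $\theta\Xi$ has trivial stabilizer in $\Omega^\Gamma$. The triples $(G,T,\theta\eta)$ with $\eta\in\Xi$ are then regular, and by (Y3) the sheaves $\pi_{\theta\eta,b}$ are pairwise non-isomorphic. Let $e_b$ be the sum of the central idempotents of the representations $\tau_{\theta\eta}$, $\eta\in\Xi$, of $K\subset G_b(F)$.

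\begin{lem}\label{lem:cong}
Suppose that $\Xi$ contains all tame characters of $\ell$-power order.
\begin{enumerate}
\item The idempotent $e_b$ has coefficients in $\cO$.
\item If $\eta$ is tame of $\ell$-power order, then $M_\theta(b,b';V)$ and $M_{\theta\eta}(b,b';V)$ have the same semisimplified reduction.
\end{enumerate}
\end{lem}

\begin{proof}
The quotient of $\dim\tau_{\theta\eta}$ by the order of $K/\Lambda K_1$ is $|\bar T|^{-1}$ times a power of $p$. By (Y2), the sum of the characters of the $\tau_{\theta\eta}$ is divisible by $|\Xi|$. Since $|\bar T|/|\Xi|$ is prime to $\ell$, this proves (1).

By (Y2) again, $\tau_\theta$ and $\tau_{\theta\eta}$ have the same Brauer character. If $L$ is a lattice in $\tau_\theta$, then $e_{b'}i_{b'}^*T_V\cInd L$ is a perfect complex. Its rational class is $M_\theta(b,b';V)$ times the common dimension of the representations occurring in $e_{b'}$. The class of its reduction depends only on the class of $L\otimes\FF$. The same holds for $\theta\eta$, and (2) follows.
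\end{proof}

\subsection{Detecting labels by one element of inertia}

Let $\Sigma$ be a finite set of primes not dividing $2p|\Omega||\cU|$. For the rest of this section, $\Xi$ is the group of tame characters whose order is prime to all members of $\Sigma$.

\begin{dfn}
A $\Sigma$-witness for a regular triple is an element $w\in I_T$, of pro-order divisible only by $p$ and by primes in $\Sigma$, such that no coroot kills $t=\varphi_\theta(w)$.
\end{dfn}

The element $t$ does not change when $\theta$ is twisted by $\Xi$. For $\delta\in B(T)$ and a virtual representation $V$ of $\hat G$, put $F_\delta(V)=\tr(t\mid V[\delta])$.

\begin{lem}\label{lem:wit}
Suppose that $(G,T,\theta)$ has a $\Sigma$-witness $w$.
\begin{enumerate}
\item The functionals $F_\delta$ are linearly independent, and $\theta\Xi$ has trivial stabilizer in $\Omega^\Gamma$.
\item The set $\Delta(b,b')=\Delta_{\theta\eta}(b,b')$ is independent of $\eta\in\Xi$ and of $\ell$.
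\item The following are equivalent: $\KC(G,T,\theta)$; the equality $\Delta(b,b')=\{b-b'\}$ for all $b,b'$; the equality $\tr(w\mid M_\theta(b,b';V))=F_{b-b'}(V)$ for all $b,b',V$.
\end{enumerate}
\end{lem}

\begin{proof}
The image of $S$ in $\hat T/Z(\hat G)$ is finite, and its order is divisible only by primes dividing $2|\Omega|$. Indeed, the $\Gamma$-coinvariants of the coroot lattice can be computed one irreducible component at a time, and are killed by the order of the automorphism group of that component.

Suppose that $n(ts)=ts'$ with $n\in\Omega$ and $s,s'\in S$. Since the orders are coprime, $n$ fixes the image of $t$ in the adjoint group. This image is regular and has order prime to $|\Omega|$, so $n=1$. Hence the finite map $\hat T\to\hat T/\Omega$ is injective and unramified on $tS$. So every regular function on $tS$ is the restriction of a linear combination of characters of $\hat G$. As $\tr(ts\mid V)=\sum_\delta F_\delta(V)\delta(s)$, the $F_\delta$ are independent. An element of $\Omega^\Gamma$ that stabilizes $\theta\Xi$ fixes $t$, and so is trivial.

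By \eqref{eq:mult}, the trace of $w$ on $M_{\theta\eta}(b,b';V)$ is the sum of the $F_\delta(V)$ over $\delta\in\Delta_{\theta\eta}(b,b')$. By (1) these traces determine the set. This gives (3). It also gives (2), by Lemma \ref{lem:indep} and by Lemma \ref{lem:cong} applied to each prime dividing $|\Xi|$.
\end{proof}

\subsection{Descent to a centralizer}

Let $(G,T,\theta)$ have a $\Sigma$-witness $w$. Let $\gamma\in T(F)$ be a non-central element of prime order $\ell\notin\Sigma\cup\{p\}$, with connected centralizer $H$. We assume that
\begin{equation}\label{eq:cases}
G^0=T\qquad\text{or}\qquad\ell\nmid2|\Omega||\cU|.
\end{equation}
In the second case $\gamma\in T(F)_0$, and its centralizers in $G$ and in $\sG$ are automatically connected.

The triple $(H,T,\theta)$ is regular and has the same witness. A Howe factorization for $G$ restricts to one for $H$, possibly with repeated twisted Levi subgroups. The group $K^+$ is a product of filtration subgroups of $T$ and of root groups, and $\gamma$ acts on the latter through $\alpha(\gamma)$. Hence the group $K_H$ attached to $(H,T,\theta)$ and $b$ is the centralizer of $\gamma$ in $K$. The associated reductive $k$-group $\sH$ is the centralizer of $\gamma$ in $\sG$. We write $\tau^H_\theta$, $\kappa^H$ and $f_b$ for the analogues of $\tau_\theta$, $\kappa$ and $e_b$, and put $\sigma=\mathrm{Ad}(\gamma)$. Computations related to the next lemma appear in \cite{CF2}.

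\begin{lem}\label{lem:brauer}
The idempotent $f_b$ lifts $\Br(f_be_b)$.
\end{lem}

\begin{proof}
We first compute $\tr\tau_{\theta\eta}(\gamma g)$ for $\eta\in\Xi$ and $\ell$-regular $g\in K_H/\Lambda$.

Write $\cV=\cV^\gamma\perp\cV'$. Up to a sign character, $\kappa|_{K_H}$ is the tensor product of $\kappa^H$ and the Weil representation $\omega'$ of $\cV'$. Let $L$ be a lattice in $\omega'$ stable under $K_H$ and the Heisenberg group. The Heisenberg operators form a basis of $\mathrm{End}(L)$, which $\gamma$ permutes with one fixed point. So $L\otimes\FF$ has exactly one non-free Jordan block for $\gamma$, and $\hat H^0(\gamma,L\otimes\FF)$ is a line. Let $\xi'$ be the Teichm\"uller lift of the character of $K_H$ on this line. Every eigenspace of $g$ in $L$, other than the one for $\xi'(g)$, is free over $\cO[\gamma]$. Therefore $\tr\omega'(\gamma g)=\xi'(g)\tr\omega'(\gamma)$. Both traces are $\pm1$, because $\gamma g$ and $\gamma$ fix no non-zero vector of $\cV'$ \cite{Ger,Tho}. We conclude that
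\[ \tr\kappa(\gamma g)=c\,\xi(g)\tr\kappa^H(g), \]
with $c\ne0$ and $\xi$ a quadratic character of $K_H/\Lambda K_H^+$. The restriction of $\xi$ to $T(F)$ lies in $\Xi$.

Next, apply (Y2) to $\gamma g$ and group the terms by the cosets $\sH(k)h$ with $h^{-1}\gamma h\in\bar T$. Each coset contributes a root of unity times the character of $\bar T\cdot\sH(k)$ attached to the $h$-conjugate of $(\sT,\phi_{-1}\eta)$. If $G^0=T$ there is only the trivial coset. Suppose that the character for some $h$, twisted by $\xi$, equals the one attached to $(\sT,\phi_{-1}\eta')$ with $\eta'\in\Xi$. By the orthogonality relations of \cite{DL}, the coset then contains an element that normalizes $\sT$ and whose lift to $\Omega^\Gamma$ stabilizes $\theta\Xi$. So the coset is trivial, by Lemma \ref{lem:wit}. Altogether
\[ \tr\tau_{\theta\eta}(\gamma g)=c_\eta\tr\tau^H_{\theta\eta\xi}(g)+\psi_\eta(g), \]
where $c_\eta\ne0$ and $\psi_\eta$ is a combination of characters of representations killed by $f_b$.

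Now let $f$ be a block idempotent of $K_H/\Lambda$ occurring in $f_b$. Like every block idempotent, it is supported on $\ell$-regular elements. Hence $\tr(\gamma f\mid\tau_{\theta\eta})=c_\eta\tr(f\mid\tau^H_{\theta\eta\xi})$, and this is non-zero for some $\eta\in\Xi$. For a lattice $L'$ in this $\tau_{\theta\eta}$, the module $fL'\otimes\FF$ is not free over $\FF[\gamma]$. Lemma \ref{lem:tate} gives $f\Br(e_b)\ne0$. As $\Br(e_b)$ is a central idempotent, $f\Br(e_b)\equiv f$. Summing over $f$ proves the lemma.
\end{proof}

\begin{pro}\label{pro:desc}
$\KC(H,T,\theta)$ implies $\KC(G,T,\theta)$.
\end{pro}

\begin{proof}
Fix $b,b'\in B(T)$. The automorphism $\sigma$ acts on $\Sht_G$ and its cohomology as the element $(\gamma,\gamma)\in G_b(F)\times G_{b'}(F)$. Proposition \ref{pro:smith} and Lemma \ref{lem:brauer} give
\begin{equation}\label{eq:desc}
\tr\bigl(\sigma w\mid C_G(f_be_b,f_{b'}e_{b'};\cS_V)\bigr)=\tr\bigl(\sigma w\mid C_H(f_b,f_{b'};\cS_V|_H)\bigr).
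\end{equation}
By Facts \ref{fct:perf} and \ref{fct:act} and Lemma \ref{lem:wit}(2), the left side is $\sum_{\delta\in\Delta(b,b')}c_\delta F_\delta(V)$, with constants $c_\delta$ independent of $V$.

On the right, both $\sigma$ and $w$ act trivially on the stalk cohomology of $\cS_V|_H$. For $\sigma$ this is because $\gamma$ lies in the connected group $T$, which fixes a point of each Schubert cell of $H$. For $w$ it is because the stalks are sums of Tate twists over the splitting field of $T$. Filtering by Schubert cells, we see that the right side depends only on the Euler characteristics of the stalks.

The stalk of $\cS_V$ at the point given by $\lambda\in X_*(T)$ has Euler characteristic $(-1)^{\langle2\rho_G,\lambda\rangle}\dim V[\lambda]$, where $2\rho_G$ is the sum of the positive roots; see \cite{Lus} and \cite[\S5]{HKW}. We may thus replace $\cS_V|_H$ by the Satake sheaf of the virtual representation $V_H$ of $\hat H$ with
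\[ \dim V_H[\lambda]=(-1)^{\langle2\rho_G-2\rho_H,\lambda\rangle}\dim V[\lambda]. \]
Modulo $2$, both $2\rho_G$ and $2\rho_H$ are $\Gamma$-invariant, so the sign depends only on the class of $\lambda$ in $B(T)$. By hypothesis and Lemma \ref{lem:wit}, $\KC(H,T,\theta\eta)$ holds for all $\eta\in\Xi$. Fact \ref{fct:perf} now shows that the right side of \eqref{eq:desc} is $\pm|\Xi|\,dd'\,F_{b-b'}(V)$. Here $d,d'$ are the dimensions of $\tau_\theta^H$ for $b$ and $b'$, and the sign does not depend on $V$.

Linear independence of the $F_\delta$ gives $b-b'\in\Delta(b,b')$. This holds for every $b'$, and the sets $\Delta(b,b')$ are disjoint. Hence $\Delta(b,b')=\{b-b'\}$.
\end{proof}

\subsection{Totally ramified tori}

When $R=R_0$, the group $T(F)$ may have no non-central element of prime order $\ell\neq p$ even though the packet is not a singleton. We deal with this by enlarging the center.

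\begin{pro}\label{pro:ram}
$\KC(G,T,\theta)$ holds for every regular triple with $R=R_0$ that satisfies $(*)$.
\end{pro}

\begin{proof}
Here $G^0=T$, and $(*)$ provides a witness with $\Sigma=\varnothing$. We use induction on $|R|$ and the trace criterion of Lemma \ref{lem:wit}(3).

We first modify $G$ twice without changing $R$. Pull-back along a homomorphism that is an isomorphism on adjoint groups commutes with Hecke operators, by the proof of \cite[Theorem IX.6.1]{FS}. The construction of $\tau_\theta$ is compatible with such homomorphisms as well.

Let $G^\flat\to G$ be a tame $z$-extension with kernel $Z$, and pull back $T$ and $\theta$. The lifts of $b$ to $B(T^\flat)$ form a torsor under $B(Z)$, and so do the lifts of its class to $B(G^\flat)$. The pull-back of $\pi_{\theta\chi,b}$ is the sum of the corresponding representations over these lifts. Each irreducible $V$ extends to a representation $V^\flat$ of $\hat G^\flat$. If $b^\flat-b'^\flat$ has the same image in $\pi_1(G^\flat)_\Gamma$ as the weights of $V^\flat$, then $V^\flat[b^\flat-b'^\flat]=V[b-b']$. So the criterion for $G^\flat$ implies the one for $G$, and we may assume that $G_{\rm der}$ is simply connected.

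Now put $G^\sharp=G\rtimes T_\ad$, $T^\sharp=T\times T_\ad$ and $\theta^\sharp=\theta\boxtimes1$. The center $Z^\sharp=\{(z,\bar z^{-1}):z\in T\}$ is a torus, and $B(T^\sharp)=B(T)\times B(T_\ad)$. For $b\in B(T)$ we have $G^\sharp_b(F)=G_b(F)T^\sharp(F)$. So $\pi_{\theta^\sharp\chi,b}$ pulls back to the irreducible sheaf $\pi_{\theta\chi|_{T(F)},b}$. For $b\notin B(T)$ it pulls back to zero. Applying the criterion for $G^\sharp$ to representations inflated from $\hat G$ gives the criterion for $G$. It remains to treat $G^\sharp$.

Suppose that $T_\ad(F)$ has an element $\gamma$ of prime order $\ell\ne p$. Then $(1,\gamma)\in T^\sharp(F)$ is non-central. Its centralizer is connected, since the derived group is simply connected. Proposition \ref{pro:desc} and the inductive hypothesis apply.

Otherwise, put $X=X_*(T_\ad)$. Since $R=R_0$, the group $X_{I_F}$ is finite of order prime to $p$, and $T_\ad(F)$ is an extension of $(X_{I_F})^\Fr$ by a pro-$p$ group. Hence $(X_{I_F})^\Fr=0$, and therefore $X_\Gamma=0$. As $X=X_*(T^\sharp)/X_*(Z^\sharp)$, every $\delta\in B(T^\sharp)$ is the class of a central cocharacter. This cocharacter is a one-dimensional representation of $\hat G^\sharp$ whose Hecke operator is $\Act_\delta$. That operator is translation by a $Z^\sharp$-bundle, so it sends $\pi_{\theta^\sharp,b}$ to $\pi_{\theta^\sharp,b-\delta}$.
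\end{proof}

\begin{cor}\label{cor:generic}
Let $(G,T,\theta)$ satisfy $(*)$ and have a $\Sigma$-witness. Suppose that each $\alpha\in R\smallsetminus R_0$ is non-trivial on an element of $T(F)$ of prime order $\ell$, with $\ell\notin\Sigma$ and $\ell\nmid2p|\Omega||\cU|$. Then $\KC(G,T,\theta)$ holds.
\end{cor}

\begin{proof}
The hypotheses pass to the centralizer of such an element. Proposition \ref{pro:desc} reduces us to the case $R=R_0$, which is Proposition \ref{pro:ram}.
\end{proof}

\section{Changing the ground field and the character}\label{sec:bc}

A given triple need not satisfy the hypotheses of Corollary \ref{cor:generic}. We show that it does after an unramified base change and a tame twist, and that both operations can be undone.

We use two standard facts. Fargues--Scholze parameters are compatible with reduction modulo $\ell$, since excursion operators are defined integrally. Two parameters that factor through a finite group of order prime to $\ell$ are conjugate as soon as their reductions are.

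\subsection{Unramified base change}

For $E/F$ unramified of degree $r$, put $G_r=\mathrm{Res}_{E/F}G$, $T_r=\mathrm{Res}_{E/F}T$ and $\theta_r=\theta\circ N_{E/F}$. Suppose that $r\equiv1$ modulo a sufficiently divisible integer. Then $\mathrm{Gal}(\bar F/E)$ and $\Gamma$ have the same image in $\mathrm{Aut}(X_*(T))$. The triple $(G_r,T_r,\theta_r)$ is regular, has the same groups $\Lambda$ and $\cU$, and inherits $(*)$. We have $B(T_r)=B(T)$, and the inclusion $T\to T_r$ induces multiplication by $r$ on this group, which is injective. Put $\mu_r=(\mu,\dots,\mu)$.

\begin{pro}\label{pro:bc}
Given a regular triple and $b,b',\mu$, there is an integer $N$ with the following property. If $r\equiv1\pmod N$ is prime and \eqref{eq:kc} holds for $(G_r,T_r,\theta_r)$ and $(rb,rb',\mu_r)$, then it holds for $(G,T,\theta)$ and $(b,b',\mu)$.
\end{pro}

\begin{proof}
We take $N$ large and divisible by $4p$ and by the orders of all characters and finite groups attached to the given data. Let $\ell=r$ and let $\sigma$ generate $\mathrm{Gal}(E/F)$, so that $G_r^\sigma=G$. The group $K_r$ attached to $\theta_r$ and $rb$ satisfies $K_r^\sigma=K$. The order of a finite group with an action of $\sigma$ is congruent to the number of fixed points. So $K_r/\Lambda$ has pro-order prime to $r$.

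\emph{The types.} We claim that $\tr\tau_{\theta_r}\equiv\tr\tau_\theta$ on $K$. In (Y2) for $\theta_r$, the terms not fixed by $\sigma$ come in groups of $r$ equal terms. In the fixed terms the character values agree. The Green functions are congruent, because the Deligne--Lusztig variety of a group is the $\sigma$-fixed locus in that of its Weil restriction \cite[Theorem 3.2]{DL}. This proves the claim for $\tau^0$.

The restriction of $\kappa_r$ to $K$ lies over $\hat\theta$, so it equals $\kappa\otimes\nu$ for a representation $\nu$ of $K/K^+$. The trace form of an extension of finite fields of odd degree has an orthonormal basis, so $\cV_r\cong\cV^{\oplus r}$ as a symplectic $K^0$-module. The sign characters agree on $K^0$, by their description on tori in \cite[Theorem 3.4]{FKS}. Hence $\tr\kappa_r=(\tr\kappa)^r$ on $K^0$. The values of $\tr\kappa$ there lie in $\Q(\zeta_N)$ and are units at $r$. So $\tr\nu\equiv1$, and the claim follows. The same argument applies to $\theta\chi$ and to $b'$. Consequently $\Br$ sends the central idempotent of $\tau_{(\theta\chi)_r}$ to that of $\tau_{\theta\chi}$.

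\emph{The parameters.} The reductions of $\pi_{\theta_r,rb}$ and $\pi_{\theta,b}$ are irreducible, as $r$ is banal for both groups. Since $\dim\tau_{\theta_r}$ is prime to $r$, Lemma \ref{lem:tate} shows that the second occurs in $\hat H^0(\sigma,-)$ of the first. Feng's theorem \cite[Theorem 9.1.1 and Example 9.1.2]{Fen} then says that, modulo $r$, the parameter of the Frobenius twist of the first is the base change of the parameter of the second. The Frobenius twist is trivial, because the character of $\tau_{\theta_r}$ takes values in $\Q(\zeta_N)$. Viewed as parameters of $W_E$, both have image of order prime to $r$, so they are conjugate in characteristic zero. By Lemma \ref{lem:ext}, $\varphi_{\theta_r,rb}$ is $\hat T_r$-conjugate to the composite of $\varphi=\varphi_{\theta,b}$ with the diagonal map ${}^LG\to{}^LG_r$.

\emph{The traces.} Let $V=r_\mu$ and $w\in W_{F_\mu}\cap W_E$. The Satake sheaf of $\mu_r$ pulls back to $\cS_V^{\otimes r}$ on the Hecke stack of $G$. For any $\cS$, the trace of $w$ on $C_G(a,a';\cS)$ is an $\cO$-linear combination of its traces on the stalks of $\cS$ along the $w$-stable Schubert cells. The coefficients do not depend on $\cS$. The stalk traces of $\cS_V$ lie in $\Z_r$, which contains $\sqrt p$, so they are congruent to their $r$-th powers. Modulo $r$ we may therefore replace $\cS_V^{\otimes r}$ by $\cS_V$.

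Apply Proposition \ref{pro:smith}(1), with $a$ the idempotent of $\tau_{\theta_r}$ and $a'$ the sum of those of the $\tau_{(\theta\chi)_r}$, $\chi\in\cU$. Cancel the dimensions of the types, which are units. With $\delta=b-b'$ we obtain
\begin{align*}
\tr(w\mid M_\theta(b,b';V))&\equiv\tr(w\mid M_{\theta_r}(rb,rb';V^{\boxtimes r}))=\tr(\varphi(w)\mid V^{\otimes r}[r\delta])\\
&\equiv\tr(\varphi(w)\mid V[\delta])^r\equiv\tr(\varphi(w)\mid V[\delta]).
\end{align*}
For the second congruence, write $V^{\otimes r}[r\delta]$ as the sum of the spaces $V[\delta_1]\otimes\dots\otimes V[\delta_r]$ with $\sum\delta_i=r\delta$. Cyclic permutation fixes only the tuple $(\delta,\dots,\delta)$.

By \eqref{eq:mult}, the first and last terms are sums of at most $\dim V$ roots of unity whose orders are bounded independently of $r$. For large $r$ they are equal. Finally, $W_{F_\mu}\cap W_E$ and $W_{F_\mu}$ have the same image under $\varphi$.
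\end{proof}

\subsection{Twisting the character}

\begin{lem}\label{lem:untwist}
Let $(G,T,\theta)$ be regular. Let $\ell\nmid 2p$ be a prime dividing neither the order of $\theta$ nor the degree of the splitting field of $T$. If $\eta$ is tame of $\ell$-power order, then $(G,T,\theta\eta)$ is regular, and $\KC(G,T,\theta\eta)$ implies $\KC(G,T,\theta)$.
\end{lem}

\begin{proof}
Let $\Xi$ be generated by $\cU$ and the tame characters of $\ell$-power order. The stabilizer of $\theta\Xi$ stabilizes $\theta\cU$, so it is trivial. The reductions of $\pi_{\theta,b}$ and $\pi_{\theta\eta,b}$ have the same constituents. Write $\varphi_{\theta,b}=\varphi_{\theta\chi}$ and $\varphi_{\theta\eta,b}=\varphi_{\theta\eta\chi'}$. Then $\varphi_{\theta\chi}$ and $\varphi_{\theta\chi'}$ have conjugate reductions and images of order prime to $\ell$. So $\chi=\chi'$ by Lemma \ref{lem:ext}. By Lemma \ref{lem:cong}, the two sides of \eqref{eq:kc} for $\theta$ now have the same reduction. They factor through a finite group of order prime to $\ell$, so they are isomorphic.
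\end{proof}

Let $m$ be the order of Frobenius on $X_*(T)^{I_F}$. Let $n\equiv1\pmod m$ be large and let $E/F$ be unramified of degree $n$. For each divisor $d>1$ of $m$, Zsigmondy's theorem provides a prime $\ell_{n,d}$ modulo which $q$ has order $nd$. In particular $\ell_{n,d}>n$.

\begin{lem}\label{lem:primes}
If $n$ is large enough, the following hold.
\begin{enumerate}
\item Each $\alpha\in R\smallsetminus R_0$ is non-trivial on an element of $T(E)$ of order $\ell_{n,d}$, for some $d$.
\item There are tame characters $\eta_d$ of $T(E)/\Lambda$, killed by $\ell_{n,d}$, such that no $\alpha^\vee$ with $\alpha\in R\smallsetminus R_0$ kills the image of $I_T$ under the parameter of $\prod_d\eta_d$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Y=X_*(T)^{I_F}$, and decompose $Y\otimes\Q=\bigoplus_{d\mid m}Y_d$ according to the order of the eigenvalues of Frobenius. A root $\alpha\notin R_0$ is non-zero on some $Y_d$, and $d>1$ because $T$ is elliptic. Being rational, $\alpha$ is non-zero on each eigenspace in $Y_d\otimes\overline\Q$. For large $\ell$ the same holds in $Y/\ell Y$. Now $q^n$ has order $d$ modulo $\ell=\ell_{n,d}$. So the $E$-rational $\ell$-torsion of the maximal unramified subtorus of $T$ is one of these eigenspaces. This proves (1).

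Apply the same reasoning to $X^*(T)^{I_F}$ and the coroots. It gives an element $y_d$ of $(\hat T^{I_F})^\circ[\ell]$ with $\Fr(y_d)=y_d^{q^n}$, where $\Fr$ is an arithmetic Frobenius. Since $\ell>|R|$, we can choose $y_d$ outside the kernel of every coroot that is non-zero on the $d$-part. A surjection $I_F\to\langle y_d\rangle$ extends to a cocycle of $W_E$ that is trivial on $\Fr$. Let $\eta_d$ be the corresponding character. It is trivial on $\Lambda$, because $y_d$ dies in the coinvariants $\hat T_\Gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kc}}

Fix $b,b',\mu$. Choose a large prime $r_1\equiv1\pmod m$ as in Proposition \ref{pro:bc}. Then choose a larger prime $r_2\equiv1\pmod m$ as in the same proposition, applied to $(G_{r_1},T_{r_1},\theta_{r_1})$ and $(r_1b,r_1b',\mu_{r_1})$. With $n=r_1r_2$, it suffices to prove $\KC(G_n,T_n,\theta_n)$.

Let $\Sigma=\{\ell_{n,d}\}$, and let $\eta=\prod_d\eta_d$ be the character of $T_n(F)$ given by Lemma \ref{lem:primes}(2). The image of $I_T$ under the parameter of the character $\theta_n\eta$ is a finite subgroup of $\hat T_n$. By $(*)$, its $p$-part contains an element $t_p$ killed by no coroot coming from $R_0$. Its $\Sigma$-part is a quotient of tame inertia, so it is cyclic, say with generator $y$. The set of coroots of $G_n$ that do not kill $y$ is $\Gamma$-stable. By the choice of $\eta$, it therefore contains all coroots coming from $R\smallsetminus R_0$. Hence no coroot kills $t_py$, and a suitable preimage of $t_py$ in $I_T$ is a $\Sigma$-witness for $(G_n,T_n,\theta_n\eta)$.

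Lemma \ref{lem:primes}(1), applied with $r_1$ in place of $n$, provides elements of $T_{r_1}(F)\subset T_n(F)$ of orders $\ell_{r_1,d}$. These primes are large and do not lie in $\Sigma$. Corollary \ref{cor:generic} gives $\KC(G_n,T_n,\theta_n\eta)$. Removing the factors $\eta_d$ one at a time by Lemma \ref{lem:untwist}, we obtain $\KC(G_n,T_n,\theta_n)$. \qed

\begin{thebibliography}{BMHN}

\bibitem[BMHN]{BMHN} A.~Bertoloni Meli, L.~Hamann, K.~H.~Nguyen, \emph{Compatibility of the Fargues--Scholze correspondence for unitary groups}, arXiv:2207.13193.

\bibitem[BMN]{BMN} A.~Bertoloni Meli, K.~H.~Nguyen, \emph{The Kottwitz conjecture for unitary PEL-type Rapoport--Zink spaces}, J. Reine Angew. Math. 796 (2023).

\bibitem[CF1]{CF1} S.~Cotner, T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I: Kaletha's parametrization}, arXiv:2609.16381.

\bibitem[CF2]{CF2} S.~Cotner, T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

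\bibitem[DL]{DL} P.~Deligne, G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[Far]{Far} L.~Fargues, \emph{Cohomologie des espaces de modules de groupes $p$-divisibles et correspondances de Langlands locales}, Ast\'erisque 291 (2004).

\bibitem[FS]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fen]{Fen} T.~Feng, \emph{Modular functoriality in the local Langlands correspondence}, arXiv:2312.12542 (numbering as cited in \cite{CF2}).

\bibitem[FKS]{FKS} J.~Fintzen, T.~Kaletha, L.~Spice, \emph{A twisted Yu construction, Harish-Chandra characters, and endoscopy}, Duke Math. J. 172 (2023).

\bibitem[G\'er]{Ger} P.~G\'erardin, \emph{Weil representations associated to finite fields}, J. Algebra 46 (1977).

\bibitem[Ham]{Ham} L.~Hamann, \emph{Compatibility of the Fargues--Scholze and Gan--Takeda local Langlands}, arXiv:2109.01210.

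\bibitem[HKW]{HKW} D.~Hansen, T.~Kaletha, J.~Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).

\bibitem[HC]{HC} Harish-Chandra, \emph{Admissible invariant distributions on reductive $p$-adic groups}, University Lecture Series 16, AMS, 1999.

\bibitem[HT]{HT} M.~Harris, R.~Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Studies 151, 2001.

\bibitem[Kal18]{KalIso} T.~Kaletha, \emph{Rigid inner forms vs isocrystals}, J. Eur. Math. Soc. 20 (2018).

\bibitem[Kal19]{KalReg} T.~Kaletha, \emph{Regular supercuspidal representations}, J. Amer. Math. Soc. 32 (2019).

\bibitem[Lus]{Lus} G.~Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque 101--102 (1983).

\bibitem[Pen]{Peng} H.~Peng, \emph{Fargues--Scholze correspondence and endoscopic classification for special orthogonal and unitary groups}, arXiv:2503.04623.

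\bibitem[Rap]{Rap} M.~Rapoport, \emph{Non-Archimedean period domains}, Proc. ICM Z\"urich 1994, Birkh\"auser, 1995.

\bibitem[Rog]{Rog} J.~Rogawski, \emph{An application of the building to orbital integrals}, Compositio Math. 42 (1980/81).

\bibitem[Sch]{Sch} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

\bibitem[Shi]{Shin} S.~W.~Shin, \emph{On the cohomology of Rapoport--Zink spaces of EL-type}, Amer. J. Math. 134 (2012).

\bibitem[Tak]{Tak} Y.~Takaya, \emph{Geometry around unramified CM points}, arXiv:2609.24667.

\bibitem[Tho]{Tho} T.~Thomas, \emph{The character of the Weil representation}, J. London Math. Soc. 77 (2008).

\bibitem[TV]{TV} D.~Treumann, A.~Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem[Yu]{Yu} J.-K.~Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. 14 (2001).

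\end{thebibliography}

\end{document}
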